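# Positivity of q-weight multiplicities for all symmetrizable Kac–Moody algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L(\lambda)$ be an integrable highest weight module over a symmetrizable Kac–Moody algebra, and let $\mu\le\lambda$ be dominant. We prove that Lusztig's $q$-analogue of $\dim L(\lambda)_\mu$ has nonnegative coefficients if and only if $\mu$ is a weight of $L(\lambda)$. We give a cancellation-free formula for the coefficients and realize them by a filtration of the weight space. Positivity was previously known in finite and affine type. The proof rests on a cohomology vanishing theorem. The same method gives a positive $q$-analogue of imaginary root multiplicities and an exact count of the corresponding homomorphisms between Verma modules.

## 1. Introduction

Let $\mathfrak g=\mathfrak n_-\oplus\mathfrak h\oplus\mathfrak n$ be a symmetrizable Kac–Moody algebra over $\mathbb C$, and let $\mathfrak b=\mathfrak h\oplus\mathfrak n$. We use the notation of [Kac]: $\alpha_i,\alpha_i^\vee,e_i,f_i,\Delta_+,Q_+,P_+,W,\rho$, and the standard invariant form $(\cdot|\cdot)$.

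The character of $L(\lambda)$, $\lambda\in P_+$, is determined by the multiplicities of its dominant weights. Kim, Lee and Oh [KLO] point out how little is known about the structure of these numbers beyond finite type. They find tableau formulas for certain families of dominant maximal weights of affine algebras, all of which reduce to finite type. We prove a structure theorem for every dominant weight of every $L(\lambda)$.

Define $\mathcal P_q$ by $\prod_{\alpha\in\Delta_+}(1-qe^{-\alpha})^{-\operatorname{mult}\alpha}=\sum_\beta\mathcal P_q(\beta)e^{-\beta}$. Lusztig's $q$-weight multiplicity is
$$K_{\lambda\mu}(q)=\sum_{w\in W}(-1)^{\ell(w)}\,\mathcal P_q\big(w(\lambda+\rho)-\mu-\rho\big).$$
By the Weyl–Kac formula,
$$K_{\lambda\mu}(q)=[e^\mu]\ \operatorname{ch}L(\lambda)\prod_{\alpha\in\Delta_+}\Big(\frac{1-e^{-\alpha}}{1-qe^{-\alpha}}\Big)^{\operatorname{mult}\alpha}.\tag{1}$$
In particular $K_{\lambda\mu}(1)=\dim L(\lambda)_\mu$. The basic problem is whether the coefficients are nonnegative for dominant $\mu$, and what they count.

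### Previous results

* **Finite type.** Lusztig [Lu] and Kato [Kat] identified $K_{\lambda\mu}$ with a normalized affine Kazhdan–Lusztig polynomial, which gives positivity. Brylinski [Bry] and Broer [Bro] showed that it is the Poincaré polynomial of a filtration on $L(\lambda)_\mu$; see also [JLZ]. Combinatorial formulas are known in type A [LS] and in further classical cases [CKL, GILL].
* **Affine type.** Viswanath [Vi] showed, for every symmetrizable $\mathfrak g$, that the $K_{\lambda\mu}$ are the coefficients of $\operatorname{ch}L(\lambda)$ in Hall–Littlewood functions. He proved partial positivity results in affine type. Slofstra [S1], building on [FGT], proved positivity and a filtration theorem for all affine algebras. This settled a corrected form of a conjecture of Braverman and Finkelberg [BF].
* **Indefinite type.** The best result we know of is also in [S1]. It requires the support of $\lambda-\mu$ to have components of finite or affine type. So it excludes every $\mu$ for which $\lambda-\mu$ involves all the simple roots.

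### New results

Let $S=\bigoplus_kS^k$ be the symmetric algebra of the restricted dual of $\mathfrak n$. This is the ring of polynomial functions on $\mathfrak n$, with the $\mathfrak b$-action induced by the adjoint action.

**Theorem A.** *Let $\mathfrak g$ be any symmetrizable Kac–Moody algebra, and let $\lambda,\mu\in P_+$ with $\mu\le\lambda$. If $\mu$ is a weight of $L(\lambda)$, then*
$$H^p(\mathfrak n,\,S\otimes L(\lambda))_\mu=0\qquad\text{for all }p>0,$$
*and*
$$K_{\lambda\mu}(q)=\sum_{k\ge0}q^k\dim\big\{f\in S^k_{\mu-\lambda}\ :\ e_i^{\lambda(\alpha_i^\vee)+1}f=0\text{ for all }i\big\}.\tag{2}$$
*In particular $K_{\lambda\mu}(q)\in\mathbb Z_{\ge0}[q]$. If $\mu$ is not a weight of $L(\lambda)$, then $K_{\lambda\mu}(q)$ has a negative coefficient.*

The grading can be read off from the weight space. For $\gamma>0$, let $R$ act on $L(\lambda)_{\mu+\gamma}$ by $1/\operatorname{ht}\gamma$. Put
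$$\mathcal F_k=\{v\in L(\lambda)_\mu\ :\ (Rx)^{k+1}v=0\text{ for all }x\in\mathfrak n\},\qquad\mathcal F_{-1}=0.$$
This is an explicit form of the polynomial-degree filtration of [S1]. As shown there, it is Brylinski's filtration in finite type and the principal Heisenberg filtration in affine type.

**Corollary B.** *Let $\mu$ be a dominant weight of $L(\lambda)$.*

1. *We have $K_{\lambda\mu}(q)=\sum_kq^k\dim\mathcal F_k/\mathcal F_{k-1}$.*
2. *Coefficientwise, $K_{\lambda\mu}\le K_{\lambda+\nu,\mu+\nu}$ for $\nu\in P_+$, and $q^{\operatorname{ht}(\mu'-\mu)}K_{\lambda\mu'}\le K_{\lambda\mu}$ for every dominant weight $\mu'\ge\mu$ of $L(\lambda)$.*
3. *For every Verma module $M(\nu)$, $\nu\in\mathfrak h^*$, the singular vectors of weight $\nu+\mu$ in $M(\nu)\otimes L(\lambda)$ form a space of dimension $\dim L(\lambda)_\mu$.*

The method also applies to $\lambda=0$. Call $\beta\in Q_+$ *fundamental* if its support is connected, $\beta(\alpha_i^\vee)\le0$ for all $i$, and $(\beta|\beta)<0$. By [Kac, Theorem 5.4], the positive roots of negative norm are exactly the $W$-conjugates of the fundamental elements. Put
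$$r(\beta)=\sum_{n\ge1}\operatorname{mult}(\beta/n),\qquad I_\beta(q)=\sum_kq^k\dim(S^k)^{\mathfrak n}_{-\beta}.$$
Thus $r(\beta)=\operatorname{mult}\beta$ when $\beta$ is indivisible.

**Theorem C.** *Let $\beta$ be fundamental. Then $H^p(\mathfrak n,S)_{-\beta}=0$ for $p\ge2$, and $H^1(\mathfrak n,S^{k-1})_{-\beta}\cong(S^k)^{\mathfrak n}_{-\beta}$. Consequently*
$$[e^{-\beta}]\prod_{\alpha\in\Delta_+}\Big(\frac{1-e^{-\alpha}}{1-qe^{-\alpha}}\Big)^{\operatorname{mult}\alpha}=(1-q^{-1})\,I_\beta(q),\qquad I_\beta(1)=r(\beta).$$

This is a counterpart, in indefinite type, of the strong Macdonald theorems of [FGT, S2].

**Theorem D.** *Let $\beta$ be fundamental. For every $\nu\in\mathfrak h^*$,*
$$\dim\operatorname{Hom}_{\mathfrak g}\big(M(\nu-\beta),M(\nu)\big)=\begin{cases}r(\beta)&\text{if }2(\nu+\rho|\beta)=(\beta|\beta),\\0&\text{otherwise.}\end{cases}$$

At a generic point of the hyperplane, this follows from the Kac–Kazhdan determinant [KK]. The new assertion is that the dimension does not jump at any point of the hyperplane.

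**Example.** Take the Cartan matrix with rows $(2,-3)$ and $(-3,2)$. Let $\beta=3\alpha_1+3\alpha_2$, and let $\Lambda_1$ be the first fundamental weight. Then
$$K_{\Lambda_1,\Lambda_1-\beta}=2q^2+2q^3+q^4+q^6,\qquad I_\beta=q^2+q^3+q^4+q^6.$$
Here $I_\beta(1)=4=\operatorname{mult}\beta+\operatorname{mult}(\beta/3)$.

### Method

Following [Te, FGT, S1], we compute the Laplacian of the Chevalley–Eilenberg complex for a Kähler metric. The resulting identity, Proposition 1, is in substance Slofstra's. We include a direct proof.

One term of that identity is built from the form $(\cdot|\cdot)$ on the root lattice. When the form is indefinite, this term need not be nonnegative. The new ingredient is Lemma 2. It shows that on vectors of weight $\mu$, the negative part of this term is always absorbed by the term coming from $\mu$.

The coefficients in (2) are dimensions of explicit spaces. We do not construct a charge statistic on crystals.

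## 2. The Laplacian

### 2.1. The complex

Fix $\lambda,\mu\in P_+$ with $\mu\le\lambda$, and write $L=L(\lambda)$. After tensoring with a one-dimensional module, we may assume that $\lambda$ is real on the split real form of $\mathfrak h$. In Sections 2–4 we work over $\mathbb R$. This does not affect any dimensions.

Let $y\mapsto y^t$ be the anti-involution of $\mathfrak g$ that fixes $\mathfrak h$ and exchanges $e_i$ and $f_i$. By [Kac, Theorem 11.7]:

* the form $(y|z^t)$ is positive definite on $\mathfrak n$;
* $L$ has an inner product for which the adjoint of $y$ is $y^t$.

Choose an orthonormal basis $(E_a)$ of $\mathfrak n$ consisting of root vectors. Let $\gamma_a$ be the root of $E_a$, and put $h_a=\operatorname{ht}\gamma_a$ and $F_a=E_a^t$. Write $[E_a,E_b]=\sum_cN_{ab}^cE_c$, and let $\gamma^\sharp\in\mathfrak h$ correspond to $\gamma\in\mathfrak h^*$ under the form. Transposition and invariance of the form give
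$$[F_a,F_b]=-\sum_cN_{ab}^cF_c,\qquad[E_a,F_b]=\delta_{ab}\gamma_a^\sharp-\sum_kN_{bk}^aE_k-\sum_kN_{ak}^bF_k.\tag{3}$$

Let $x_a\in S^1$ be the coordinates dual to the $E_a$, and let $\partial_a=\partial/\partial x_a$. Let $\Lambda$ be the exterior algebra on a second copy $\xi_a$ of these coordinates, with contractions $\iota_a$. Both $x_a$ and $\xi_a$ have weight $-\gamma_a$.

Put $C=\Lambda\otimes S\otimes L$, graded by exterior degree. Its weight spaces are finite dimensional, and its weights are $\le\lambda$. All operator sums below are finite on each vector. The space $H^*(\mathfrak n,S\otimes L)_\mu$ is the cohomology of $C_\mu$ with respect to
$$D=\sum_a\xi_a\,E_a|_{S\otimes L}-\tfrac12\sum_{a,b,c}N_{ab}^c\,\xi_a\xi_b\iota_c.$$

Give $S$ and $\Lambda$ the inner products in which monomials are orthogonal and
$$\Big\|\prod_ax_a^{k_a}\Big\|^2=\prod_ak_a!,\qquad\|\xi_{a_1}\cdots\xi_{a_p}\|^2=(h_{a_1}\cdots h_{a_p})^{-1}$$
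for distinct $a_1,\dots,a_p$. Then $x_a^*=\partial_a$ and $\xi_a^*=\iota_a/h_a$. Give $C$ the tensor product inner product. Since $C_\mu$ is finite dimensional, its cohomology is isomorphic to the space of harmonic elements
$$\mathcal H=\{\omega\in C_\mu:D\omega=D^*\omega=0\}.$$
This isomorphism respects the exterior and polynomial degrees.

For $\omega\in C_\mu$ define
$$\omega_a=\xi_a^*\omega,\qquad Q_k\omega=\sum_{b,c}N_{kc}^b\,x_c\omega_b,$$
$$\mathcal B(\omega)=\sum_{a,b}(\gamma_a|\gamma_b)\langle x_a\omega_a,x_b\omega_b\rangle+\sum_a(\mu|\gamma_a)\|\omega_a\|^2.$$

### 2.2. The connection

Write $w=w_-+w_{\mathfrak b}$ according to $\mathfrak g=\mathfrak n_-\oplus\mathfrak b$. Let $H$ be the invertible derivation of $\mathfrak n_-$ with $HF_a=h_aF_a$. For $w\in\mathfrak g$, define endomorphisms $X(w)$ and $\Gamma(w)$ of $\mathfrak n_-$ by
$$X(w)z=[w,z]_-,\qquad\Gamma(w)Hz=H[w,z]_--[Hw_-,z].\tag{4}$$
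For $w\in\mathfrak h\oplus\mathfrak n_-$, both equal $\operatorname{ad}w$.

Extend $X(w)$ to a derivation of $S$ by identifying $F_a$ with $x_a$. Extend $\Gamma(w)$ to an even derivation of $\Lambda$ by identifying $F_a$ with $\xi_a$. By (3),
$$\begin{aligned}X(E_a)&=-\sum_{b,c}N_{ab}^c\,x_b\partial_c,&X(F_a)&=-\sum_{b,c}N_{ab}^c\,x_c\partial_b,\\\Gamma(E_a)&=-\sum_{b,c}\frac{h_b}{h_c}N_{ab}^c\,\xi_b\iota_c,&\Gamma(F_a)&=-\sum_{b,c}N_{ab}^c\,\xi_c\iota_b.\end{aligned}$$
In particular $X(E_a)$ is the action of $E_a$ on $S$.

Put $\nabla(w)=\Gamma(w)+X(w)+w|_L$ and $\nabla_a=\nabla(E_a)$. The formulas above give $\nabla_a^*=\nabla(F_a)$. They also give
$$\nabla_b^*\xi_a=\xi_a\nabla_b^*+\sum_cN_{ab}^c\xi_c,\qquad\xi_b^*\nabla_a=\nabla_a\xi_b^*-\sum_dN_{ab}^d\xi_d^*.\tag{5}$$
Since $h_a+h_b=h_c$ whenever $N_{ab}^c\ne0$, we have $\sum_a\xi_a\Gamma(E_a)=-\frac12\sum N_{ab}^c\xi_a\xi_b\iota_c$. Therefore
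$$D=\sum_a\xi_a\nabla_a.$$

**Proposition 1.** *For $\omega\in C_\mu$,*
$$\|D\omega\|^2+\|D^*\omega\|^2=\sum_ah_a^{-1}\|\nabla_a\omega\|^2+\sum_k\|Q_k\omega\|^2+\mathcal B(\omega).$$

**Proof.** *Step 1: reduction to curvature.* Since $\xi_b^*\xi_a=\delta_{ab}h_a^{-1}-\xi_a\xi_b^*$,
$$D^*D+DD^*=\sum_ah_a^{-1}\nabla_a^*\nabla_a+\sum_{a,b}\big(\xi_a\nabla_a\nabla_b^*\xi_b^*-\nabla_b^*\xi_a\,\xi_b^*\nabla_a\big).$$
Substitute (5) and rename indices. The last sum becomes $\sum_{a,b}\xi_aZ_{ab}\xi_b^*$, where
$$Z_{ab}=[\nabla_a,\nabla_b^*]+\sum_kN_{ak}^b\nabla_k^*+\sum_kN_{bk}^a\nabla_k+\sum_{k,l}N_{kl}^aN_{kl}^b.$$
Put $\Theta_{ab}=[\nabla(E_a),\nabla(F_b)]-\nabla([E_a,F_b])$. By (3),
$$Z_{ab}=\Theta_{ab}+\delta_{ab}\nabla(\gamma_a^\sharp)+\sum_{k,l}N_{kl}^aN_{kl}^b.\tag{6}$$
The operator $\Theta_{ab}$ is a sum of contributions from the three tensor factors. The contribution of $L$ is zero, because $L$ is a $\mathfrak g$-module. The other two, $\Theta_{ab}^\Lambda$ and $\Theta_{ab}^S$, are derivations, so we compute them on $\mathfrak n_-$.

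*Step 2: the exterior factor.* Let $E\in\mathfrak n$ and $y,z\in\mathfrak n_-$. By (4),
$$\begin{aligned}\big([\Gamma(E),\Gamma(y)]-\Gamma([E,y])\big)Hz={}&\Gamma(E)[y,Hz]-H[[E,y],z]_-\\&-[y,H[E,z]_-]-[z,H[E,y]_-].\end{aligned}$$
We claim that this is symmetric in $y$ and $z$. The second line is clearly symmetric. The first line, minus the same expression with $y$ and $z$ exchanged, equals
$$\Gamma(E)H[y,z]-H[E,[y,z]]_-=0.$$
Here we used the Jacobi identity and the fact that $H$ is a derivation.

Write $\Theta_{ab}^\Lambda=\sum_{c,d}t_{abd}^c\,\xi_c\iota_d$. The claim says that $h_dt_{abd}^c$ is symmetric in $b$ and $d$. Since contractions anticommute,
$$\sum_{a,b}\xi_a\Theta_{ab}^\Lambda\xi_b^*=\sum_{a,b,c,d}\frac{h_dt_{abd}^c}{h_bh_d}\,\xi_a\xi_c\iota_d\iota_b=0.\tag{7}$$

*Step 3: the symmetric factor.* By the Jacobi identity,
$$\Theta_{ab}^SF_d=\big[F_b,[E_a,F_d]_{\mathfrak b}\big]_-.$$
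The coefficient of $F_c$ in this element is $\big([E_c,F_b]\,\big|\,[E_a,F_d]_{\mathfrak b}\big)$. By (3), it equals
$$g_{abcd}=\delta_{ad}\delta_{bc}(\gamma_a|\gamma_b)+\sum_kN_{kd}^aN_{kc}^b.$$
Using $x_c\partial_d=\partial_dx_c-\delta_{cd}$, we obtain
$$\Theta_{ab}^S=\sum_{c,d}g_{abcd}\,\partial_dx_c-\delta_{ab}(\gamma_a|\gamma_a)-\sum_{k,l}N_{kl}^aN_{kl}^b.\tag{8}$$

*Step 4: summation.* The vector $\omega_a$ has weight $\mu+\gamma_a$, so $\nabla(\gamma_a^\sharp)\omega_a=(\mu+\gamma_a|\gamma_a)\omega_a$. Combining (6), (7) and (8) gives
$$\sum_{a,b}\langle Z_{ab}\omega_b,\omega_a\rangle=\sum_{a,b,c,d}g_{abcd}\langle x_c\omega_b,x_d\omega_a\rangle+\sum_a(\mu|\gamma_a)\|\omega_a\|^2.$$
The right side is $\sum_k\|Q_k\omega\|^2+\mathcal B(\omega)$. ∎

## 3. The indefinite term

Write $\beta=\lambda-\mu=\sum_{i\in T}m_i\alpha_i$ with all $m_i>0$. Thus $T$ is the support of $\beta$, which we regard as a subdiagram of the Dynkin diagram. Write $\gamma_a=\sum_in_{ai}\alpha_i$.

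For $\omega\in C_\mu$, we have $\omega_a=0$ unless $\gamma_a\le\beta$. For $i\in T$, define
$$u_i=\frac1{m_i}\sum_an_{ai}\,x_a\omega_a\in C_\mu,\qquad s_i=\sum_an_{ai}\|\omega_a\|^2.$$

**Lemma 2.** *For all $i\in T$ we have $s_i\ge m_i\|u_i\|^2$. Moreover, with all indices in $T$,*
$$\begin{aligned}\mathcal B(\omega)={}&\sum_i(\lambda|\alpha_i)\,m_i\|u_i\|^2+\sum_{i<j}|(\alpha_i|\alpha_j)|\,m_im_j\|u_i-u_j\|^2\\&+\sum_i(\mu|\alpha_i)\big(s_i-m_i\|u_i\|^2\big).\end{aligned}$$
*Every term on the right is nonnegative.*

**Proof.** Consider the operator $\sum_an_{ai}x_a\partial_a$. It multiplies a monomial of weight $-\gamma$ in $S$ by the coefficient of $\alpha_i$ in $\gamma$. Every monomial of $S$ that occurs in $C_\mu$ has $\gamma\le\beta$. Since $u_i\in C_\mu$, it follows that
$$\sum_an_{ai}\|\partial_au_i\|^2\le m_i\|u_i\|^2.$$
By the Cauchy–Schwarz inequality,
$$m_i\|u_i\|^2=\sum_an_{ai}\langle\omega_a,\partial_au_i\rangle\le s_i^{1/2}\big(m_i\|u_i\|^2\big)^{1/2}.$$
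This proves the inequality.

Expanding the $\gamma_a$ in simple roots gives
$$\mathcal B(\omega)=\sum_{i,j}(\alpha_i|\alpha_j)m_im_j\langle u_i,u_j\rangle+\sum_i(\mu|\alpha_i)s_i.$$
Substitute $2\langle u_i,u_j\rangle=\|u_i\|^2+\|u_j\|^2-\|u_i-u_j\|^2$. The first sum becomes
$$\sum_i(\beta|\alpha_i)m_i\|u_i\|^2-\sum_{i<j}(\alpha_i|\alpha_j)m_im_j\|u_i-u_j\|^2.$$
Now use $\beta=\lambda-\mu$ and $(\alpha_i|\alpha_j)\le0$ for $i\ne j$. The terms are nonnegative because $\lambda$ and $\mu$ are dominant. ∎

The last rearrangement is the one Kac uses for dimension vectors in the fundamental region of a quiver [Kac80].

By Proposition 1 and Lemma 2, every $\omega\in\mathcal H$ has the following properties.

* **(H1)** $Q_k\omega=0$ for all $k$.
* **(H2)** The map $i\mapsto u_i$ is constant on each connected component of $T$, and $u_i=0$ if $(\lambda|\alpha_i)>0$.
* **(H3)** $s_i=m_i\|u_i\|^2$ if $(\mu|\alpha_i)>0$.

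**Proposition 3.** *Suppose that each connected component of $T$ contains an $i$ with $(\lambda|\alpha_i)>0$ or $(\mu|\alpha_i)>0$. If $\omega\in\mathcal H$ and $u_i=0$ for all $i\in T$, then $\omega$ has exterior degree $0$.*

**Proof.** We must show that every $\omega_a$ is zero. Let $J=\{j\in T:(\mu|\alpha_j)=0\}$. By (H3), $s_i=0$ for $i\in T\setminus J$. Hence $\omega_a=0$ unless $E_a$ lies in the subalgebra $\mathfrak n_J$ generated by the $e_j$ with $j\in J$. If $J$ is empty, we are done.

We claim that $J$ is of finite type. Let $J'$ be a connected component of $J$. For $j\in J'$ we have $(\beta|\alpha_j)=(\lambda|\alpha_j)$, so
$$\sum_{i\in J'}m_i(\alpha_i|\alpha_j)=(\lambda|\alpha_j)+\sum_{i\in T\setminus J'}m_i|(\alpha_i|\alpha_j)|\ge0.$$
If this were zero for all $j\in J'$, then $J'$ would be a component of $T$ violating the hypothesis. So the Cartan matrix $A'$ of $J'$ and the positive vector $m=(m_i)_{i\in J'}$ satisfy $A'm\ge0$ and $A'm\ne0$. By [Kac, Theorem 4.3], this is possible only in finite type.

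Consequently $e=\sum_{j\in J}e_j$ is a principal nilpotent element of a finite-dimensional semisimple Lie algebra. By $\mathfrak{sl}_2$-theory,
$$[\mathfrak h+\mathfrak n_J,\,e]=\mathfrak n_J.\tag{9}$$

For $y\in\mathfrak b$, let $\varphi_{y,b}\in S^1$ be the linear function $x\mapsto x_b([y,x])$ on $\mathfrak n$. Then
$$\sum_b\varphi_{y,b}\,\omega_b=0.\tag{10}$$
Indeed, for $y=E_k$ the left side is $Q_k\omega$, which vanishes by (H1). For $y\in\mathfrak h$ it is $\sum_i\alpha_i(y)m_iu_i$, which vanishes by assumption.

Let $y$ run over a basis of $\mathfrak h+\mathfrak n_J$. Then (10) is a finite linear system over $S$ in the unknowns $\omega_b$ with $E_b\in\mathfrak n_J$. By (9), its matrix has full column rank at $x=e$. So some maximal minor is a nonzero element of $S$. By Cramer's rule, this minor annihilates every $\omega_b$. Since $C$ is a free module over the domain $S$, every $\omega_b$ is zero. ∎

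## 4. Proofs of Theorems A and C

### Proof of Theorem A

Suppose that $\mu$ is a weight of $L$. Then
$$\text{each connected component of }T\text{ contains an }i\text{ with }(\lambda|\alpha_i)>0.\tag{11}$$
To see this, take a nonzero vector $f_{i_p}\cdots f_{i_1}v_\lambda$ of weight $\mu$. The rightmost factor $f_i$ from a given component commutes with all factors to its right. So $f_iv_\lambda\ne0$, which means $(\lambda|\alpha_i)>0$. The proofs of the vanishing and of (2) use only condition (11).

Let $\omega\in\mathcal H$. By (11) and (H2), all $u_i$ vanish. By Proposition 3, $\omega$ has exterior degree $0$. This proves the vanishing of higher cohomology.

By (1), the coefficient of $q^k$ in $K_{\lambda\mu}$ is the Euler characteristic of $(\Lambda\otimes S^k\otimes L)_\mu$. Hence
$$K_{\lambda\mu}(q)=\sum_kq^k\dim(S^k\otimes L)^{\mathfrak n}_\mu.$$
Let $L^\vee$ be the restricted dual of $L$. The space $(S^k\otimes L)^{\mathfrak n}_\mu$ consists of the $\mathfrak n$-homomorphisms $L^\vee\to S^k$ that shift weights by $\mu$. The module $L^\vee$ is generated by a vector of weight $-\lambda$, and by [Kac, Corollary 10.4],
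$$L^\vee\cong U(\mathfrak n)\Big/\sum_iU(\mathfrak n)\,e_i^{\lambda(\alpha_i^\vee)+1}.$$
Evaluating homomorphisms on the generator gives (2).

Finally, suppose that $\mu$ is not a weight of $L$. Then $K_{\lambda\mu}(1)=0$. The coefficient of $q^{\operatorname{ht}(\lambda-\mu)}$ is $1$, because only $w=1$ contributes to it. So some other coefficient is negative. ∎

### Proof of Theorem C

Take $\lambda=0$ and $\mu=-\beta$, so that $C=\Lambda\otimes S$. The support $T$ is connected and $(\mu|\beta)>0$. Hence the hypothesis on $T$ in Proposition 3 holds.

Consider the mutually adjoint operators
$$\kappa=\sum_ax_a\iota_a,\qquad\kappa^*=\sum_ah_a\xi_a\partial_a.$$
They are odd derivations of $C$, as is $D$, and
$$D\xi_c=-\tfrac12\sum_{a,b}N_{ab}^c\xi_a\xi_b,\qquad Dx_c=-\sum_{a,b}N_{ab}^c\xi_ax_b.$$
Anticommutators of odd derivations are derivations, so they can be computed on generators. Antisymmetry of $N_{ab}^c$ and the relation $h_a+h_b=h_c$ give
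$$\begin{aligned}(D\kappa+\kappa D)x_c&=-\sum N_{ab}^cx_ax_b=0,\\(D\kappa+\kappa D)\xi_c&=-\sum N_{ab}^c\big(\xi_ax_b+\tfrac12x_a\xi_b-\tfrac12\xi_ax_b\big)=0,\\(D\kappa^*+\kappa^*D)x_c&=\sum N_{ab}^c\big(h_b-\tfrac12h_c\big)\xi_a\xi_b=0.\end{aligned}$$
Also $(D\kappa^*+\kappa^*D)\xi_c=0$, since $\kappa^*$ vanishes on $\Lambda$.

Thus $\kappa$ and $\kappa^*$ anticommute with $D$. Taking adjoints, they also anticommute with $D^*$, so they preserve $\mathcal H$. Computing on generators in the same way gives $\kappa^2=0$ and
$$\kappa\kappa^*+\kappa^*\kappa=\operatorname{ht}\beta\quad\text{on }C_{-\beta}.$$
Therefore the complex
$$\cdots\xrightarrow{\kappa}\mathcal H^2\xrightarrow{\kappa}\mathcal H^1\xrightarrow{\kappa}\mathcal H^0\to0$$
is exact.

For $\omega\in\mathcal H$, property (H2) shows that all $u_i$ equal a single vector $u$. Hence
$$\kappa\omega=\sum_ah_ax_a\omega_a=\sum_im_iu_i=(\operatorname{ht}\beta)\,u.$$
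By Proposition 3, $\kappa$ is injective on $\mathcal H^p$ for every $p\ge1$. Exactness now gives $\mathcal H^p=0$ for $p\ge2$. It also shows that $\kappa:\mathcal H^1\to\mathcal H^0$ is an isomorphism, which raises the polynomial degree by one.

Taking Euler characteristics gives the stated coefficient of $e^{-\beta}$. Differentiate that identity at $q=1$. The derivative of the right side is $I_\beta(1)$. The derivative of the left side is
$$[e^{-\beta}]\sum_{\alpha\in\Delta_+}\operatorname{mult}(\alpha)\frac{e^{-\alpha}}{1-e^{-\alpha}}=r(\beta).$$
This completes the proof. ∎

## 5. Filtrations and Verma modules

We return to complex coefficients. Let $M$ be a $\mathfrak b$-module with diagonalizable $\mathfrak h$-action. Suppose it has an exhaustive filtration by submodules
$$0=M_{-1}\subset M_0\subset M_1\subset\cdots,\qquad M_k/M_{k-1}\cong S^k\otimes\mathbb C_\nu.$$
The finite-dimensional complex $(\Lambda\otimes M\otimes L)_{\mu+\nu}$ is then filtered, with associated graded complex $C_\mu$. The long exact sequences in cohomology give
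$$\dim(M_k\otimes L)^{\mathfrak n}_{\mu+\nu}\le\sum_{j\le k}\dim(S^j\otimes L)^{\mathfrak n}_\mu,\tag{12}$$
with equality if $H^1(C_\mu)=0$.

The Verma module $M(\nu)$ with its Poincaré–Birkhoff–Witt filtration is such a module. Its graded pieces are $S^k(\mathfrak g/\mathfrak b)\otimes\mathbb C_\nu$, and the invariant form identifies $\mathfrak g/\mathfrak b$ with $S^1$.

### Proof of Corollary B

By Theorem A, equality holds in (12). Taking $M=M(\nu)$ and $k$ large proves part 3.

For part 1 we follow the approach of [Bry, S1]. Choose $\rho^\vee\in\mathfrak h$ with $\alpha_i(\rho^\vee)=1$ for all $i$. Let $M$ be the module of polynomial functions on the affine space $\rho^\vee+\mathfrak n$. Explicitly, $M=S$ as a vector space, and $y\in\mathfrak b$ acts by
$$(y\cdot f)(x)=-df_x([y,\rho^\vee+x]).$$
The filtration by degree is of the above kind, with $\nu=0$.

Extend $\mu$ by zero on $\mathfrak n$. An element of $(M\otimes L)^{\mathfrak n}_\mu$ is a polynomial map $\Phi:\mathfrak n\to L$ satisfying
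$$(y-\mu(y))\Phi(x)=d\Phi_x([y,\rho^\vee+x])\qquad(y\in\mathfrak b,\ x\in\mathfrak n).$$
Taking $y=\rho^\vee+x$ gives
$$\big(\rho^\vee-\mu(\rho^\vee)\big)\Phi(x)=-x\,\Phi(x).$$
Let $\Phi_k$ be the homogeneous part of degree $k$. Then $\Phi_0=v$ lies in $L_\mu$, and for $k\ge1$ the map $\Phi_k$ takes values in $\bigoplus_{\gamma>0}L_{\mu+\gamma}$. The last equation therefore gives
$$\Phi_k(x)=(-Rx)^kv.$$

So the map $\Phi\mapsto v$ is injective. Its source has dimension $K_{\lambda\mu}(1)=\dim L_\mu$, so it is bijective. It identifies the $\Phi$ of degree at most $k$ with $\mathcal F_k$. Equality in (12) now proves part 1.

For part 2, note that $(\lambda+\nu,\mu+\nu)$ inherits condition (11), so (2) applies to this pair. Increasing $\lambda$ weakens the conditions in (2), which gives the first inequality.

The coordinates $x_a$ attached to simple roots are $\mathfrak n$-invariant. Multiply by the monomial of weight $\mu-\mu'$ in these coordinates. This embeds the space in (2) for $(\lambda,\mu')$ into the space for $(\lambda,\mu)$, and it raises degrees by $\operatorname{ht}(\mu'-\mu)$. The second inequality follows. ∎

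### Proof of Theorem D

The space of homomorphisms is $M(\nu)^{\mathfrak n}_{\nu-\beta}$. By (12) and Theorem C, its dimension is at most $I_\beta(1)=r(\beta)$ for every $\nu$.

Put $\psi(\nu)=2(\nu+\rho|\beta)-(\beta|\beta)$. The Casimir operator acts on $M(\nu)$ by $(\nu+2\rho|\nu)$ [Kac, §§2.5–2.6]. Hence
$$2\sum_aF_aE_a=\psi(\nu)\quad\text{on }M(\nu)_{\nu-\beta}.\tag{13}$$
So there are no nonzero singular vectors of this weight unless $\nu$ lies in the hyperplane $\Pi=\{\psi=0\}$.

The singular vectors form the kernel of a matrix whose entries are polynomials in $\nu$. By semicontinuity, it suffices to find $r(\beta)$ independent singular vectors at a generic point $\nu_0\in\Pi$.

Let $G_\eta(\nu)$ be the Gram matrix of the contravariant form on $M(\nu)_{\nu-\eta}$, in a fixed basis of $U(\mathfrak n_-)_{-\eta}$. The Kac–Kazhdan formula [KK] states that, up to a nonzero constant,
$$\det G_\eta(\nu)=\prod_{\alpha\in\Delta_+}\prod_{n\ge1}\big(2(\nu+\rho|\alpha)-n(\alpha|\alpha)\big)^{\operatorname{mult}(\alpha)\,\mathcal P_1(\eta-n\alpha)}.$$
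Since $(\beta|\beta)\ne0$, the linear factor indexed by $(\alpha,n)$ vanishes identically on $\Pi$ if and only if $n\alpha=\beta$. Therefore $G_\eta(\nu_0)$ is invertible for $\eta<\beta$. Along a line transverse to $\Pi$, the determinant $\det G_\beta$ vanishes at $\nu_0$ to order exactly $r(\beta)$.

For $\gamma_a\le\beta$, regard $E_a$ and $F_a$ as matrices between the weight spaces of weights $\nu-\beta$ and $\nu-\beta+\gamma_a$. Contravariance says $G_{\beta-\gamma_a}E_a=F_a^{\mathsf T}G_\beta$. So (13) gives
$$\psi\,G_\beta^{-1}=2\sum_{\gamma_a\le\beta}F_a\,G_{\beta-\gamma_a}^{-1}\,F_a^{\mathsf T}.$$
The right side is regular at $\nu_0$. Thus $G_\beta^{-1}$ has at most a simple pole along the transverse line. By the Smith normal form, the corank of $G_\beta(\nu_0)$ equals the order of vanishing of its determinant, which is $r(\beta)$.

The radical of the contravariant form on $M(\nu_0)$ is a submodule, and it is zero in all weights strictly above $\nu_0-\beta$. Hence every vector in $\ker G_\beta(\nu_0)$ is singular. ∎

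## References

[BF] A. Braverman, M. Finkelberg, *Pursuing the double affine Grassmannian I*, Duke Math. J. 152 (2010).

[Bro] B. Broer, *Line bundles on the cotangent bundle of the flag variety*, Invent. Math. 113 (1993).

[Bry] R. K. Brylinski, *Limits of weight spaces, Lusztig's q-analogs, and fiberings of adjoint orbits*, J. Amer. Math. Soc. 2 (1989).

[CKL] H. Choi, D. Kim, S. J. Lee, *Lusztig q-weight multiplicities and Kirillov–Reshetikhin crystals*, arXiv:2412.20757.

[FGT] S. Fishel, I. Grojnowski, C. Teleman, *The strong Macdonald conjecture and Hodge theory on the loop Grassmannian*, Ann. of Math. 168 (2008).

[GILL] T. Gerber, B. Ion, C. Lecouvey, C. Lenart, *Quantized Howe-type dualities via Koornwinder polynomials and the X=K phenomenon*, arXiv:2607.03966.

[JLZ] A. Joseph, G. Letzter, S. Zelikson, *On the Brylinski–Kostant filtration*, J. Amer. Math. Soc. 13 (2000).

[Kac] V. G. Kac, *Infinite dimensional Lie algebras*, 3rd ed., Cambridge University Press, 1990.

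[Kac80] V. G. Kac, *Infinite root systems, representations of graphs and invariant theory*, Invent. Math. 56 (1980).

[KK] V. G. Kac, D. A. Kazhdan, *Structure of representations with highest weight of infinite-dimensional Lie algebras*, Adv. Math. 34 (1979).

[Kat] S.-I. Kato, *Spherical functions and a q-analogue of Kostant's weight multiplicity formula*, Invent. Math. 66 (1982).

[KLO] J. S. Kim, K.-H. Lee, S.-j. Oh, *Weight multiplicities and Young tableaux through affine crystals*, arXiv:1703.10321.

[LS] A. Lascoux, M.-P. Schützenberger, *Sur une conjecture de H. O. Foulkes*, C. R. Acad. Sci. Paris 286 (1978).

[Lu] G. Lusztig, *Singularities, character formulas, and a q-analog of weight multiplicities*, Astérisque 101–102 (1983).

[S1] W. Slofstra, *A Brylinski filtration for affine Kac–Moody algebras*, Adv. Math. 229 (2012); arXiv:1012.2095.

[S2] W. Slofstra, *Twisted strong Macdonald theorems and adjoint orbits*, arXiv:1105.2971.

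[Te] C. Teleman, *Lie algebra cohomology and the fusion rules*, Comm. Math. Phys. 173 (1995).

[Vi] S. Viswanath, *Kostka–Foulkes polynomials for symmetrizable Kac–Moody algebras*, Sém. Lothar. Combin. 58 (2008), Article B58f.
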